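\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\rn}{\mathbb{R}^N}
\newcommand{\al}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\dl}{\delta}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\osc}{\operatornamewithlimits{osc}}

\begin{document}
\title{A Wiener-Type Criterion for Singular Parabolic Diffusion Equations in the Sub-Critical Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

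\begin{abstract}
Given an arbitrary cylindrical domain, we ask which lateral boundary points are regular for all singular parabolic equations of $p$-laplacian type with coefficients measurable in space and time. The answer is a Wiener test for the $p$-capacity that survives the removal of sets of small Hausdorff content of dimension $N-\frac p{2-p}$. At each point the test is necessary and sufficient for all $p\in(1,2)$, with at most one exception. It follows from a boundary modulus of continuity with the exponent $\frac1{p-1}$, valid in the whole singular range, and from a converse construction, valid in any domain.
\vskip.2truecm
\noindent{\bf AMS Subject Classification (2020):} Primary 35K67, 35B65; Secondary 35B45, 31C45
\vskip.2truecm
\noindent{\bf Key Words}: Parabolic $p$-laplacian, sub-critical range, Wiener criterion, elliptic $p$-capacity, Hausdorff content.
\end{abstract}

\section{Introduction}
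Let $E\subset\rn$, $N\ge2$, be bounded and open, and write $E_T=E\times(0,T]$ and $S_T=\partial E\times[0,T]$. We study the equation
\begin{equation}\label{eq}
u_t-\dvg\A(x,t,u,Du)=0\quad\text{weakly in }E_T,
\end{equation}
where $\A$ is measurable and, for some $1<p<2$ and $C_o,C_1>0$,
\begin{equation}\label{str}
\A(x,t,u,\xi)\cdot\xi\ge C_o|\xi|^p,\qquad|\A(x,t,u,\xi)|\le C_1|\xi|^{p-1}.
\end{equation}
Nothing else is asked of $\A$ or of $\partial E$. The numbers $\{p,N,C_o,C_1\}$ are the data.

Let $g\in C(\overline{E_T})\cap L^p(0,T;W^{1,p}(E))$. A \emph{solution with lateral values $g$} is a bounded weak solution $u\in C([0,T];L^2(E))$ of \eqref{eq} with $u-g\in L^p(0,T;W^{1,p}_o(E))$. It is continuous in the interior \cite{DB}. We call $x_o\in\partial E$ \emph{universally $p$-regular} if
\[
\lim_{E_T\ni(x,t)\to(x_o,t_o)}u(x,t)=g(x_o,t_o)
\]
for all $t_o\in(0,T)$, all $\A$ satisfying \eqref{str} with some constants, all $g$, and all solutions with lateral values $g$.

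Throughout the paper
\[
q=\frac1{p-1},\qquad\vt=\frac p{2-p},\qquad d_*=N-\vt .
\]
Thus $d_*>0$ exactly in the sub-critical range $p<\frac{2N}{N+1}$. Let $\cp_p$ be the elliptic $p$-capacity relative to $\rn$. For $K$ compact, $0\le d\le N$ and $m>0$, put
\[
\cp_{p,d}(K;m)=\inf\Big\{\cp_p\Big(K\setminus\bigcup_iB_{\ell_i}(x_i)\Big):\ \sum_i\ell_i^{\,d}<m\Big\},
\]
where the balls are open and the family may be empty. Fix $x_o\in\partial E$, let $K_\rho=\overline B_\rho(x_o)\setminus E$, and for $\al>0$ define
\begin{equation}\label{delta}
\dl(\rho)=\frac{\cp_p(K_\rho)}{\rho^{N-p}},\qquad
\dl_{d,\al}(\rho)=\sup_{0<\beta\le1}\ \beta^\al\,\frac{\cp_{p,d}(K_\rho;\beta\rho^d)}{\rho^{N-p}} .
\end{equation}
The second quantity discounts the capacity carried by sets of small $d$-dimensional content. One has $\dl_{d,\al}\le\dl$ and $\dl_{0,\al}=\dl$. Finally, let
\[
Q_\rho(\om)=B_\rho(x_o)\times(t_o-\om^{2-p}\rho^p,\,t_o+\om^{2-p}\rho^p).
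\]

\begin{theorem}\label{T1}
Let $1<p<2$, and let $d\in[0,N]$ satisfy $d>d_*$. There are positive constants $\al,c,\gm$, depending only on the data and $d$, with the following property. Let $u$ be a solution with lateral values $g$. Suppose that $Q_R(\om)\subset\rn\times(0,T)$, and that $|u-g(x_o,t_o)|\le\om$ in $Q_R(\om)\cap E_T$. Then for $0<\rho<R$
\begin{equation}\label{main}
\sup_{Q_\rho(\om)\cap E_T}|u-g(x_o,t_o)|\le\gm\,\om\exp\Big\{-c\int_{\sqrt{\rho R}}^R[\dl_{d,\al}(s)]^{\frac1{p-1}}\frac{ds}s\Big\}+\osc_{Q_R(\om)\cap S_T}g .
\end{equation}
\end{theorem}

The discount in \eqref{delta} reflects a real loss, and this is so in every domain.

\begin{theorem}\label{T2}
Let $1<p<\frac{2N}{N+1}$, and suppose that
\begin{equation}\label{thin}
\int_0^1[\dl_{d_*,\al}(\rho)]^{s}\frac{d\rho}\rho<\infty\quad\text{for some }\al>0\text{ and }0<s<\frac1{p-1}.
\end{equation}
Then there is $\Lm=\Lm(N,p,\al,s)$ such that, for each $t_o\in(0,T)$, one can find a measurable $a:E_T\to\{\Lm^{-1},1\}$, a smooth $g$, and a solution $u$ of
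\begin{equation}\label{eqa}
u_t-\dvg\big(a(x,t)|Du|^{p-2}Du\big)=0
\end{equation}
with lateral values $g$, for which
\[
\liminf_{E_T\ni(x,t)\to(x_o,t_o)}u(x,t)\le\tfrac12,\qquad g(x_o,t_o)=1 .
\]
\end{theorem}

Together the two theorems give the criterion.

\begin{corollary}\label{C1}
Let $x_o\in\partial E$. For every $p\in(1,2)$, with at most one exception, $x_o$ is universally $p$-regular if and only if
\begin{equation}\label{test}
\int_0^1[\dl_{\max\{d_*,0\},\al}(\rho)]^{\frac1{p-1}}\frac{d\rho}\rho=\infty\quad\text{for every }\al>0 .
\end{equation}
The exceptional value, if there is one, depends on $E$ and $x_o$, and does not exceed $\frac{2N}{N+1}$.
\end{corollary}

For Lebesgue's spine the test is explicit, and it changes form at $p=2-\frac2N$.

\begin{corollary}\label{C2}
Let $N\ge3$. Near $x_o=0$ let $\rn\setminus E$ coincide with $\{x_N\ge0,\ |x'|\le\phi(x_N)\}$, where $\phi$ is continuous and increasing, and $0<\phi(\rho)\le\rho$ for $\rho>0$. Then $0$ is universally $p$-regular if and only if
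\begin{alignat*}{2}
&\int_0^1\Big[\frac{\phi(\rho)}\rho\Big]^{\frac{N-1-p}{p-1}}\frac{d\rho}\rho=\infty,&\qquad&\text{when }2-\tfrac2N<p<2,\\
&\int_0^1\Big[\frac{\phi(\rho)}\rho\Big]^{\al}\frac{d\rho}\rho=\infty\ \text{ for every }\al>0,&&\text{when }1<p<2-\tfrac2N .
\end{alignat*}
\end{corollary}

\subsection{Novelty and Significance}
For elliptic equations of $p$-laplacian type, a point is regular exactly when $\int_0^1\dl^q\,d\rho/\rho=\infty$, whatever the coefficients are. This is due to Maz'ya \cite{Ma}, Gariepy and Ziemer \cite{GZ}, and Kilpel\"ainen and Mal\'y \cite{KM}. The same test governs lateral points of cylinders for the prototype parabolic $p$-laplacian, for all $p>1$ \cite{KL,BBGP}. There one can build barriers from elliptic solutions. This is no longer possible when the coefficients are merely measurable in time.

In the range $\frac{2N}{N+1}<p<2$, Gianazza, Liao and Lukkari \cite{GLL} proved an estimate of the form \eqref{main} with $\dl$, for operators that are monotone in $\xi$ and Lipschitz in $u$; they also discuss earlier work of Skrypnik. They asked whether these two hypotheses can be dropped, and what holds for $p\le\frac{2N}{N+1}$. For that range Gianazza and Liao \cite{GL} obtained a sufficient condition in which $\dl$ is raised to a power coming from a Harnack-type inequality. The recent Wiener criterion of Avelin and Parviainen \cite{AP} covers arbitrary space-time domains, but concerns the prototype equation and $p>\frac{2N}{N+1}$.

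Corollary~\ref{C1} answers the second question by a condition that is both necessary and sufficient. We know of no earlier such condition for the class \eqref{str} in the sub-critical range. Theorem~\ref{T1} with $d=0$ answers the first question. Theorem~\ref{T1} also yields a condition of the type found in \cite{GL}, because subadditivity of $\cp_p$ gives $\dl_{d,\al}\ge c\,\dl^{1+\al}$ for $d\le N-p$.

The dimension $d_*$ has a simple meaning. A ball of radius $\ell$ on which $u$ is of size $\ell^{-\vt}$ has intrinsic time scale $1$, and holds the mass $\ell^{d_*}$. A family of balls of small $d_*$-content can therefore store, for a while, the flux issuing from the complement of $E$. By insulating larger and larger such families for shorter and shorter times, we keep this flux away from $x_o$ at one instant. A source spread in a dimension $d>d_*$ cannot be screened in this way.

Two limits of our results should be stated. We do not decide whether the exceptional value in Corollary~\ref{C1} ever occurs. Moreover, the criterion concerns the whole class \eqref{str}, and not one given operator.

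The levels in Section~\ref{S:aux} are modelled on the iteration of \cite{KM}. In that section we also use Hedberg's splitting of the Riesz potential (see \cite[Chapter~3]{AH}). The bound on the flux in Lemma~\ref{L:mass} is the usual one from the $L^1$ theory of singular equations \cite[Chapter~VII]{DB}.

Section~\ref{S:tools} collects the tools. Sections~\ref{S:L1}--\ref{S:T1} prove Theorem~\ref{T1}, Sections~\ref{S:aux}--\ref{S:T2} prove Theorem~\ref{T2}, and Section~\ref{S:cor} proves the corollaries. The letters $\gm$ and $c$ stand for large and small positive constants. In Sections~\ref{S:L1}--\ref{S:T1} they depend only on the data and $d$.

\section{Capacity and Other Tools}\label{S:tools}
The function
\[
\rho^{N-p+\al d}\dl_{d,\al}(\rho)=\sup_{0<m\le\rho^d}m^\al\cp_{p,d}(K_\rho;m)
\]
is nondecreasing. Hence $\dl_{d,\al}$ is measurable, and for each $L>1$
\begin{equation}\label{doub}
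\dl_{d,\al}(s)\le L^{N-p+\al d}\,\dl_{d,\al}(\rho)\quad\text{if }\rho/L\le s\le\rho .
\end{equation}
It is also bounded by a constant depending on $N$ and $p$.

Let $K\subset\overline B_1$ be compact. Truncate a nearly optimal function for $\cp_p(K)$, and apply the Sobolev inequality. This gives a Lipschitz function $\psi:\rn\to[0,1]$, equal to $1$ near $K$, with
\begin{equation}\label{psi}
\int|D\psi|^p\,dx+|\{\psi>0\}|\le\gm\cp_p(K)+\varepsilon ,
\end{equation}
where $\varepsilon>0$ is arbitrary. By H\"older's inequality, $\cp_{\tilde p}(K)\le\gm\cp_p(K)$ for $1<\tilde p<p$. Displaying the dependence on $p$, we obtain
\begin{equation}\label{mono}
\dl^{(\tilde p)}_{\tilde d,\al}\le\gm\,\dl^{(p)}_{d,\al}\quad\text{if }\tilde p<p\text{ and }\tilde d\ge d .
\end{equation}

We use Frostman's lemma \cite[Chapter~8]{Mat} in this form. If a Borel set cannot be covered by balls with $\sum\ell_i^d<m$, then it carries a measure $\mu$ of mass $c(N)m$, with $\mu(B_\rho(y))\le\rho^d$ for all balls. For $d=0$ we only need $m=\frac12$, and a Dirac mass will do.

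The expansion of positivity \cite[Chapter~4, Proposition~5.1]{DGV}, applied at each time level, gives the following.

\begin{lemma}\label{L:exp}
Let $v\ge0$ be a weak super-solution of \eqref{eq}--\eqref{str} in $B_{32N\rho}(y)\times(t_1,t_2)$, and let $k,\nu\in(0,1]$. Suppose that $|\{v(\cdot,t)\ge k\}\cap B_\rho(y)|\ge\nu|B_\rho|$ for all $t\in(t_1,t_2)$. Then $v\ge ck$ in $B_{2\rho}(y)\times(t_1+4\rho^p,t_2)$, where $c$ depends only on the data and $\nu$.
\end{lemma}

The next lemma replaces the monotonicity of $\A$. For $p=2$ it is a familiar way of attaching a linear equation to a pair of vector fields (see \cite{IS}).

\begin{lemma}\label{L:freeze}
A weak super-solution $v$ of \eqref{eq}--\eqref{str} is also a weak super-solution for an operator
\[
\tilde\A(x,t,\xi)=(\mathbf M\xi\cdot\xi)^{\frac{p-2}2}\,\mathbf M\xi ,
\]
where $\mathbf M(x,t)$ is measurable and symmetric, with eigenvalues in $[c,\gm]$. The operator $\tilde\A$ is monotone and continuous in $\xi$.
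\end{lemma}
\begin{proof}
Where $Dv=0$ take $\mathbf M=\mathbf I$. Elsewhere put $e=Dv/|Dv|$ and $n=\A(x,t,v,Dv)/|Dv|^{p-1}$, so that $n\cdot e\ge C_o$ and $|n|\le C_1$. The matrix
\[
\mathbf M=(n\cdot e)^{\frac{2-p}p}\Big[\frac{n\otimes n}{n\cdot e}+\mathbf I-e\otimes e\Big]
\]
has the stated bounds, and $\tilde\A(x,t,Dv)=\A(x,t,v,Dv)$. Finally, $\tilde\A$ is the gradient of the convex function $\frac1p(\mathbf M\xi\cdot\xi)^{p/2}$.
\end{proof}

\section{An $L^1$ Estimate for Diffuse Sources}\label{S:L1}
We show that the mass emitted by a source of dimension $d>d_*$ cannot concentrate.

\begin{proposition}\label{P:ui}
Let $d\in[0,N)$ with $d>d_*$. Let $f\ge0$ be bounded, with $\int f\,dx\le1$ and $\int_{B_\rho(y)}f\,dx\le\rho^d$ for all balls. Let $z\ge0$ be a bounded weak solution of
\[
z_t-\dvg\A(x,t,Dz)=\sigma\quad\text{in }B_2\times(0,\tau],\qquad0\le\sigma(x,t)\le f(x),
\]
with $\tau\le1$ and zero initial and lateral values. Then
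\[
\sup_t\int(z-\lm)_+\,dx\le\gm\lm^{-c}\quad\text{for all }\lm\ge1 .
\]
\end{proposition}
\begin{proof}
Extend $z$ by zero. Put $b=N-d\in(0,\vt)$ and $\kappa=\frac pb-(2-p)>0$. Fix an integer $n\ge1$ with $nb>d$.

\emph{Step 1.} Consider the same problem in an arbitrary ball and time interval. Assume instead that, for all balls and times,
\begin{equation}\label{morrey}
\int_{B_\rho(y)}z\,dx\le\rho^d,\qquad\int_{B_\rho(y)}f\,dx\le\varepsilon\rho^d .
\end{equation}
We claim that there is $\gm_o\ge1$ such that, with $\eta=e^{-|x|/R}$,
\begin{equation}\label{claim}
\sup_t\int(z-\lm)_+\eta\,dx\le\gm R^d\Big[\Big(\frac{\lm_o}\lm\Big)^n+\varepsilon\lm_o^{-\kappa}\Big]\quad\text{if }\gm_oR^{-b}\le\lm_o\le\lm .
\end{equation}
Let $\nu=\min\{\kappa,2-p\}$. Define $h(s)=(s/\lm)^n$ for $s\le\lm$, and $h(s)=2-(\lm/s)^\nu$ for $s>\lm$. With $G(s)=\int_0^sh$ and $\bar s=\min\{s,\lm\}$, one checks that
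\[
G\ge(s-\lm)_+,\qquad h^p(h')^{1-p}\le\gm\,\bar s^{\,p-2}G,\qquad s^{2+\kappa}h'\ge c\,\bar s^{\,\kappa}G .
\]
Set $Y(t)=\int G(z)\eta\,dx$ and test the equation with $h(z)\eta$. Young's inequality and \eqref{morrey} give
\begin{equation}\label{Y}
Y'+c\int h'(z)|Dz|^p\eta\,dx\le\frac\gm{R^p}\int\bar z^{\,p-2}G(z)\eta\,dx+\gm\varepsilon R^d .
\end{equation}
For $k\ge\lm_o/2$, tile $\rn$ by cubes of edge $\gm k^{-1/b}$. By \eqref{morrey}, the set $\{z>k\}$ fills at most half of each cube. The edge is at most $\gm R$, so $\eta$ is comparable to a constant on each cube. Poincar\'e's inequality for $\min\{(z-k)_+,k\}$ then yields
\[
k^{2+\kappa}\int_{\{z>2k\}}\eta\,dx\le\gm\int_{\{k<z<2k\}}|Dz|^p\eta\,dx .
\]
The function $h'$ varies by a bounded factor on $(k,4k)$. Summing over $k=2^{i-1}\lm_o$, $i\ge0$, we find
\[
\int h'(z)|Dz|^p\eta\,dx\ge c\int_{\{z>\lm_o\}}\bar z^{\,\kappa}G(z)\eta\,dx .
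\]
On $\{z>\lm_o\}$ we have $R^{-p}\bar z^{\,p-2}\le\gm_o^{-p/b}\bar z^{\,\kappa}$. Hence this part of the right-hand side of \eqref{Y} is absorbed when $\gm_o$ is large. On $\{z\le\lm_o\}$, both $R^{-p}z^{p-2}G(z)$ and $\lm_o^\kappa G(z)$ are at most $\lm_o^\kappa(\lm_o/\lm)^nz$. Since $\int z\eta\,dx\le\gm R^d$,
\[
Y'+c\lm_o^\kappa Y\le\gm R^d\big[\lm_o^\kappa(\lm_o/\lm)^n+\varepsilon\big],\qquad Y(0)=0 .
\]
This proves \eqref{claim}.

\emph{Step 2.} Return to the given $z$. Testing with $\min\{z/\varepsilon,1\}$ shows that $\int z\,dx\le1$ at all times. As $z$ is bounded,
\[
\Theta=\sup_{y,\rho,t}\ \rho^{-d}\int_{B_\rho(y)}z(x,t)\,dx
\]
is finite. Assume $\Theta\ge2$. Given $y$ and $\rho\le1$, let $k=\Theta\rho^{-b}$. The function $\tilde z=k^{-1}z(y+\rho x,k^{2-p}\rho^pt)$ satisfies \eqref{morrey} with
\[
\varepsilon=\Theta^{1-p}\rho^{b\kappa}\le\Theta^{1-p}.
\]
Apply \eqref{claim} with $\lm=1/(4|B_1|)$ and $\lm_o=\gm_oR^{-b}$. Since $nb>d$, a large fixed $R$ gives
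\[
\frac1{\Theta\rho^d}\,\sup_t\int_{B_\rho(y)}z\,dx=\sup_t\int_{B_1}\tilde z\,dx\le\frac38+\gm\Theta^{1-p}.
\]
For $\rho>1$ the left-hand side is at most $\frac12$. Its supremum over $y$ and $\rho$ is $1$, and so $\Theta\le\gm$.

\emph{Step 3.} After division by this constant and a change of time scale, $z$ satisfies \eqref{morrey} with $\varepsilon=1$. For large $\lm$, use \eqref{claim} with $R=1$ and $\lm_o=\sqrt\lm$. For the remaining $\lm$, use $\int z\,dx\le1$.
\end{proof}

\section{A Lower Bound for Super-Solutions}\label{S:low}
Let $K\subset\overline B_1$ be compact, and let $v$ be defined in a cylinder $B_L\times J$, $L\ge2$. We say that $v=1$ on $K$ if $(1-v)\zeta\in L^p(J;W^{1,p}_o(B_L\setminus K))$ for all $\zeta\in C_o^\infty(B_L)$.

\begin{lemma}\label{L:mass}
Let $d\in[0,N)$ with $d>d_*$, and put $F=\cp_{p,d}(K;\frac12)$. Let $v$ be a weak super-solution in $B_3\times[-1,0]$, with $0\le v\le1$ and $v=1$ on $K$. Then
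\[
|\{v(\cdot,0)\ge cF^q\}\cap B_2|\ge c .
\]
\end{lemma}
\begin{proof}
We may assume $F>0$. Let $\mathcal M$ be the set of measures $\mu\ge0$ on $K$ with $\mu(K)\le F$ and $\mu(B_\rho(y))\le F\rho^d$ for all balls. It is convex and weakly-$*$ compact. For $\vp\in C_o^\infty(\rn)$ put
\[
\Phi(\vp,\mu)=\int|D\vp|^p\,dx+\int(1-\vp)\,d\mu .
\]
We have $\max_\mu\Phi(\vp,\mu)\ge cF$ for every $\vp$. Indeed, if $\int|D\vp|^p\ge2^{-p}F$, take $\mu=0$. If not, the definition of $F$ shows that $K\cap\{\vp\le\frac12\}$ cannot be covered by balls with $\sum\ell_i^d<\frac12$, and Frostman's lemma provides $\mu$.

The function $\Phi$ is convex in $\vp$, and affine and continuous in $\mu$. By the minimax theorem \cite{Fan}, a single $\mu\in\mathcal M$ satisfies $\Phi(\vp,\mu)\ge cF$ for all $\vp$. Any radial mollification $f$ of $\mu$ obeys the same upper bounds as $\mu$, and
\begin{equation}\label{dual}
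\int|D\vp|^p\,dx+\int(1-\vp)f\,dx\ge cF\quad\text{for all }\vp\in W^{1,p}_o(B_2).
\end{equation}

Put $H=F^q\le\gm$ and $\tau=\theta H^{2-p}\le1$, with $\theta$ small. Then $F\tau=\theta H$. Since $v=1$ on $K$, there is $e\in L^p(-\tau,0;W^{1,p}_o(B_2))$, of arbitrarily small norm, that equals $1-v$ in a fixed neighborhood of $K$. We take $\iint|De|^p$ small compared with $F\tau$. We then take $f$ supported in that neighborhood and in $B_{3/2}$.

With $\tilde\A$ from Lemma~\ref{L:freeze}, the theory of monotone operators gives a solution of
\[
z_t-\dvg\tilde\A(x,t,Dz)=f\,(v-z)\quad\text{in }B_2\times(-\tau,0]
\]
with zero initial and lateral values. Testing with $z_-$ and with $(z-v)_+$ shows that $0\le z\le v$. Let $I=\iint f(v-z)\,dxdt$. Testing with $\min\{z/\varepsilon,1\}$ and with $z$, we get
\[
\sup_t\int z\,dx\le I,\qquad\iint|Dz|^p\,dxdt\le\gm I .
\]
Insert $\vp=z+e$ in \eqref{dual} and integrate in time. On the support of $f$ we have $1-\vp=v-z$, so that
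\[
I\ge cF\tau=c\,\theta H .
\]

We next check that half of this mass is still present at $t=0$. Testing with $1-\big(\frac I{z+I}\big)^{q-1}$ gives $\iint|Dz|^p(z+I)^{-q}\le\gm I^{2-q}$. By H\"older's inequality,
\[
\iint|Dz|^{p-1}\le\gm\big(I^{2-q}\big)^{\frac{p-1}p}(\tau I)^{\frac1p}=\gm I\,(\tau I^{p-2})^{\frac1p}\le\gm\,\theta^{\frac{p-1}p}I .
\]
Now test with a cutoff function equal to $1$ on $B_{3/2}$, and fix $\theta$ small. We obtain $\int z(x,0)\,dx\ge\frac12I\ge cH$.

Proposition~\ref{P:ui} applies to $z/H$, with time measured in units of $H^{2-p}$ and with $f/F$ in place of $f$. Hence $\int\min\{z(x,0),\lm H\}\,dx\ge cH$ for a large fixed $\lm$. It follows that $|\{z(\cdot,0)\ge cH\}|\ge c$. Since $v\ge z$, the proof is complete.
\end{proof}

\begin{proposition}\label{P:low}
Let $d$ be as in Theorem~\ref{T1}. There are $L=L(N)\ge2$, and $\al,c>0$ depending on the data and $d$, with the following property. If $v$ is a weak super-solution in $B_L\times(-L,L)$, with $0\le v\le1$ and $v=1$ on $K$, then
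\[
v\ge c\Big[\sup_{0<\beta\le1}\beta^\al\cp_{p,d}(K;\beta)\Big]^q\quad\text{a.e. in }B_1\times(-1,1).
\]
\end{proposition}
\begin{proof}
Fix a number $k$ larger than the essential infimum of $v$ on $B_1\times(-1,1)$. If $d=0$, let $d_1=0$. Otherwise let $d_1$ be the midpoint of $\max\{d_*,0\}$ and $d$.

Take $\rho\le1$ and $|y|\le2$. Apply Lemma~\ref{L:mass}, rescaled to $B_\rho(y)$ and with $d_1$ in place of $d$, at every time $t>-L+1$. Then apply Lemma~\ref{L:exp} repeatedly, until the ball contains $B_1$. This takes at most $\gm+\log_2(1/\rho)$ steps, and the waiting times form a geometric series. For $L$ large we conclude that, with a constant $\kappa>0$,
\begin{equation}\label{loc}
\cp_{p,d_1}\big(K\cap\overline B_\rho(y);\tfrac12\rho^{d_1}\big)<\gm\,k^{p-1}\rho^{d_1-\kappa}.
\end{equation}
If $d=0$, the choice $y=0$, $\rho=1$ finishes the proof.

Let $d>0$ and $\rho_o\in(0,1]$. Start from $B_1$. Whenever a ball has radius $\rho\ge\rho_o$, replace it by the family provided by \eqref{loc}, keeping only the balls that meet $K$. The sum of the $d_1$-th powers of the radii is at least halved at each generation. The process therefore stops after finitely many generations.

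The final balls have radii $\ell_i<\rho_o$ and $\sum\ell_i^{d_1}\le1$. Hence $\sum\ell_i^d<\beta:=\rho_o^{d-d_1}$. The part of $K$ that they miss is contained in the union of the sets left uncovered at the single steps. By subadditivity,
\[
\cp_{p,d}(K;\beta)\le2\gm\,k^{p-1}\rho_o^{-\kappa}=2\gm\,k^{p-1}\beta^{-\al},\qquad\al=\frac\kappa{d-d_1}.\qedhere
\]
\end{proof}

\section{The Proof of Theorem~\ref{T1}}\label{S:T1}
Let $k=\sup_{Q_R(\om)\cap S_T}g$, and let $u_k$ be $(u-k)_+$ extended by zero. By \cite[Lemma~2.1]{GLL} and its proof, which use only \eqref{str}, $u_k$ is a weak sub-solution in $Q_R(\om)$. Moreover, it lies in $L^p(W^{1,p}_o(E))$ after multiplication by a cutoff function. Define
\[
\rho_j=L^{-j}R,\qquad\om_0=\om,\qquad\om_{j+1}=\big(1-c\,[\dl_{d,\al}(\rho_{j+1})]^q\big)\om_j ,
\]
with $c$ so small that $\om_{j+1}\ge\frac12\om_j$.

We claim that $u_k\le\om_j$ in $Q_{\rho_j}(\om_j)$. This holds for $j=0$. Assume it for some $j$, and measure lengths in units of $\rho_{j+1}$ and times in units of $\om_j^{2-p}\rho_{j+1}^p$. Then $v=1-u_k/\om_j$ meets the hypotheses of Proposition~\ref{P:low}, with the same data and with $K$ the rescaled set $K_{\rho_{j+1}}$. Hence $u_k\le\om_{j+1}$ in $Q_{\rho_{j+1}}(\om_j)$, which contains $Q_{\rho_{j+1}}(\om_{j+1})$.

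Given $\rho<R$, choose $j$ with $L^{-2j-2}R<\rho\le L^{-2j}R$. Since $\om_j\ge2^{-j}\om$, we have $Q_\rho(\om)\subset Q_{\rho_j}(\om_j)$. Also $\sqrt{\rho R}>\rho_{j+1}$. By \eqref{doub} and the boundedness of $\dl_{d,\al}$,
\[
\om_j\le\om\exp\Big\{-c\sum_{i=1}^j[\dl_{d,\al}(\rho_i)]^q\Big\}\le\gm\,\om\exp\Big\{-c\int_{\sqrt{\rho R}}^R[\dl_{d,\al}(s)]^q\frac{ds}s\Big\}.
\]
This bounds $u-g(x_o,t_o)$ from above as required. The same argument applies to $-u$.\qed

\section{An Auxiliary Lemma: Insulating a Small Set}\label{S:aux}
In this section and the next, $p<\frac{2N}{N+1}$, so that $p<\vt<N$. Fix $r\in(1,2)$ with $r\vt<N$, and $b\in(p,\vt)$. Put
\[
m=r+p-2,\qquad M=r\vt,\qquad d=N-M,\qquad d'=N-rb .
\]
Then $0<d<d'<N-p$ and $\frac mr+\frac pM=1$. The constants $\gm$ now depend only on $N,p,r,b$.

\subsection{A Poincar\'e Inequality outside a Family of Balls}
Let $\cS=\{B_{\ell_i}(x_i)\}$ be a countable family of balls. We write $S$ for their union and $2S$ for the union of the doubled balls. We also put
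\[
\Theta_\cS(x)=\sum_i\min\Big\{1,\frac{2\ell_i}{|x-x_i|}\Big\}^{N-1},\qquad I_1f(x)=\int\frac{f(y)}{|x-y|^{N-1}}\,dy .
\]

\begin{lemma}\label{L:ray}
There is $c_o=c_o(N)\in(0,\frac12)$ such that the following holds.

(i) The set $\{\Theta_\cS>c_o\}$ contains $2S$. It is covered by balls whose radii $s_k$ satisfy $\sum s_k^d\le\gm\sum\ell_i^d$.

(ii) Let $B$ be a ball, and let $V\in W^{1,p}(B)$ vanish on at least half of $B$. Then $|V|\le\gm I_1(|DV|\chi_{B\setminus2S})$ a.e.\ in $B\cap\{\Theta_\cS\le2c_o\}$.
\end{lemma}
\begin{proof}
If $\mu(B_\rho(y))\le\rho^d$ for all balls, then $\int\Theta_\cS\,d\mu\le\gm\sum\ell_i^d$, because $d<N-1$. Frostman's lemma gives (i).

The points $y\in B$ for which the segment $[x,y]$ meets $2S$ form a set of measure at most $\gm(N)\Theta_\cS(x)|B|$. This is at most $|B|/4$ if $c_o$ is small. Integrate $|DV|$ along $[x,y]$, and average over the remaining points $y$ with $V(y)=0$. This gives (ii).
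\end{proof}

\subsection{The Insulation Lemma}
For $j\in\mathbb Z$ let
\[
\rho_j=2^{-j},\qquad U_j=B_{\rho_j}(0),\qquad\Om(\rho)=\min\{\rho^{-d'},\rho^{-N-1}\},\qquad\Om_j=\Om(\rho_j).
\]
We shall often use that $\sum_{i\le j}\Om_i\le\gm\Om_j$. A family $\cS$ is \emph{admissible} if $\ell_i\le|x_i|/10$ for all $i$. In that case we put
\[
\|\cS\|=\sum_i\ell_i^d\,\Om(|x_i|),\qquad\zeta_\cS(x)=\inf_i\min\Big\{1,\Big(\frac{|x-x_i|}{\ell_i}-1\Big)_+\Big\},
\]
with $\zeta_\cS=1$ for the empty family. For a function $w$ we write $w_j=(w-2^{bj})_+$.

\begin{lemma}\label{L:ins}
For every $\Lm\ge1$ there is $\beta_o>0$ such that the following holds whenever $\beta\le\beta_o$ and $0<\lm<1$. Let $\cS$ be admissible, let $\psi:\rn\to[0,1]$ be Lipschitz, and put $\eta=\zeta_\cS(1-\psi)$. Let $a=\Lm^{-1}$ on $2S$, and $a=1$ elsewhere.

Let $G$ be bounded and open. Let $w\in C([0,\Lm];L^2_{\rm loc}(\rn))\cap L^p(0,\Lm;W^{1,p}_{\rm loc}(\rn))$ solve \eqref{eqa} in $G\times(0,\Lm]$, with $w\le\lm^{-1}$ and $w_+\eta\in L^p(0,\Lm;W^{1,p}_o(G))$. Assume that
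\begin{gather}
\|\cS\|\le\beta,\qquad\sum_{j\in\mathbb Z}\Om_j\int_{U_j}w_j^r(x,0)\,\eta^M\,dx\le\beta,\label{h1}\\
\Lm\lm^{-m}\int\Om(|x|)|D\psi|^p\,dx\le\beta,\qquad|\{\psi>0\}\cap U_j|\le\beta|U_j|\ \text{ if }\rho_j\ge\tfrac\lm2 .\label{h2}
\end{gather}
Then there are a time $t\in[\frac\Lm2,\Lm]$ and an admissible family $\cS'$, with $\|\cS'\|\le\gm\beta$, such that
\begin{align}
&\sum_{j\in\mathbb Z}\Om_j\int_{U_{j+1}}w_j^r(x,t)\,\eta^M\,dx\le\gm\beta,\label{c1}\\
&\sum_{j\ge1}\Om_j\int_{U_{j+1}\setminus S'}w_j^r(x,t)\,dx\le\frac{\gm\beta}\Lm .\label{c2}
\end{align}
The constant $\gm$ does not depend on $\Lm$.
\end{lemma}
\begin{proof}
Constants that depend also on $\Lm$ are written $\gm_\Lm$. Let $\cS_j$ consist of the balls of $\cS$ whose doubles meet $U_j$. Let $\sigma_j$ be the sum of $\ell_i^d$ over $\cS_j$, and let $S_j^*=\{\Theta_{\cS_j}>c_o\}$. The balls of $\cS_j$ have $|x_i|\le\frac54\rho_j$. Therefore
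\begin{equation}\label{sig}
\sum_j\Om_j\sigma_j\le\gm\beta,\qquad\int_{U_j}|D\zeta_\cS|^M\,dx\le\gm\sigma_j,\qquad|S_j^*|\le\gm\sigma_j^{N/d}.
\end{equation}

\emph{Step 1: the energy estimate.} Let $W_j=w_j^{m/p}\le\lm^{-m/p}$. Let $\eta_j=\eta\vp_j$, where $\vp_j$ is a standard cutoff function in $U_j$ equal to $1$ on $U_{j+1}$. Define
\begin{align*}
X_j&=\sup_t\int w_j^r\eta_j^M+\iint a\,\eta_j^M|DW_j|^p+\Lm\lm^{-m}\int_{U_j}|D\psi|^p,\\
P_j&=\int_{U_j}w_j^r(\cdot,0)\,\eta^M+\Lm\lm^{-m}\int_{U_j}|D\psi|^p+\sigma_j,\\
Z_j&=\rho_j^{-p}\int_0^\Lm\!\!\int_{U_j}\eta^MW_j^p .
\end{align*}
By hypothesis, $\sum\Om_jP_j\le\gm\beta$. Test the equation with $\min\{w_j^{r-1},\varepsilon^{r-2}w_j\}\eta_j^M$, use Young's inequality, and let $\varepsilon\to0$. The first two terms of $X_j$ are then bounded by
\[
\gm\int w_j^r(\cdot,0)\,\eta_j^M+\gm\iint a\,\eta_j^{M-p}|D\eta_j|^pW_j^p .
\]
The derivatives of $\psi$ and of $\vp_j$ contribute at most $\gm P_j$ and $\gm Z_j$. The gradient of $\zeta_\cS$ lives where $a=\Lm^{-1}$, and the time interval has length $\Lm$. By H\"older's inequality, its contribution is at most $\gm X_j^{m/r}\sigma_j^{p/M}$. All these terms are finite, so
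\begin{equation}\label{en}
X_j\le\gm(P_j+Z_j).
\end{equation}
Since $G$ and $w_+$ are bounded, $Z_j$ stays bounded as $j\to-\infty$. In particular, $\sum_{i\le j}\Om_iX_i<\infty$ for every $j$.

Introduce the functions
\[
V_j=\eta^{M/p}W_j+\big[1-(1-\psi)^{M/p}\big]\lm^{-m/p},\qquad f_j=|DV_j|\,\chi_{U_{j+1}\setminus2S}.
\]
For a.e.\ $t$ we have $V_j\in W^{1,p}(U_{j+1})$. Outside $2S$ we have $a=\zeta_\cS=1$. Hence $V_j\ge W_j$ there, and
\begin{equation}\label{fj}
\iint f_j^p\,dxdt\le\gm X_j .
\end{equation}

\emph{Step 2: summation over the scales.} We prove by induction on $j$ that
\begin{equation}\label{rec}
X_j\le\gm P_j+2^{-N-2}X_{j-1}.
\end{equation}
Since $\Om_i\le2^{N+1}\Om_{i-1}$, the validity of \eqref{rec} up to the index $j$ implies
\begin{equation}\label{sum}
\sum_{i\le j}\Om_iX_i\le\gm\beta .
\end{equation}

On $\{w_j>0\}$ we have $w_{j-1}\ge2^{b(j-1)}$, and so $W_j^p\le\gm\rho_j^{b(2-p)}w_{j-1}^r$. Thus
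\[
Z_j\le\gm\Lm\,\rho_j^{-(2-p)(\vt-b)}X_{j-1}.
\]
This proves \eqref{rec} for $\rho_j\ge\rho_*$, where $\rho_*>1$ depends on $\Lm$.

Now let $\rho_j<\rho_*$, and assume \eqref{rec} for all smaller indices. If $\rho_j<\lm$, then $w_j=0$ and $Z_j=0$. For $\rho_j\ge\lm/2$ we argue as follows. At each time,
\[
\{V_{j-1}>0\}\subset\{\psi>0\}\cup2S\cup\{w_{j-2}\ge2^{b(j-2)},\ \eta=1\}.
\]
By \eqref{h2}, \eqref{sig} and \eqref{sum}, the density of this set in $U_j$ is at most
\[
\beta+\gm(\sigma_j\rho_j^{-d})^{N/d}+\gm\rho_j^{-d'}X_{j-2}\le\gm_\Lm\beta .
\]
For small $\beta$, Lemma~\ref{L:ray} gives
\begin{equation}\label{pot}
W_{j-1}\le V_{j-1}\le\gm I_1f_{j-1}\quad\text{a.e. in }U_j\cap\{\Theta_{\cS_j}\le2c_o\}.
\end{equation}
We split $Z_j$ in two parts. On $U_j\setminus S_j^*$ we use \eqref{pot}, the boundedness of $I_1:L^p\to L^{Np/(N-p)}$, and H\"older's inequality on $\{V_{j-1}>0\}$. By \eqref{fj}, this part is at most $\gm(\gm_\Lm\beta)^{p/N}X_{j-1}$. On $S_j^*$ we use H\"older's inequality, \eqref{sig} and $N=d+M$. This part is at most
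\[
\Lm\rho_j^{-p}X_{j-1}^{m/r}|S_j^*|^{p/M}\le\gm\Lm(\sigma_j\rho_j^{-d})^{p/d}X_{j-1}^{m/r}\sigma_j^{p/M}\le\gm_\Lm\beta^{p/d}(X_{j-1}+\sigma_j).
\]
For $\beta_o$ small, \eqref{en} now yields \eqref{rec}. Hence \eqref{sum} holds for all $j$, and \eqref{c1} holds at all times.

\emph{Step 3: the new family.} By \eqref{fj} and \eqref{sum}, there is $t\in[\frac\Lm2,\Lm]$ at which \eqref{pot} is valid and
\begin{equation}\label{good}
\sum_j\Om_j\int f_j^p(x,t)\,dx\le\frac{\gm\beta}\Lm .
\end{equation}
We work at this time. For $i\ge1$, call a point $x\in D_i=U_{i+1}\setminus U_{i+2}$ \emph{bad} if $x\in S_i^*$, or if $\int_{B_\ell(x)}f_i^p>\ell^d$ for some $\ell>0$.

By Lemma~\ref{L:ray} and Vitali's covering lemma, the bad points of $D_i$ are covered by balls that meet $D_i$ and satisfy $\sum\ell^d\le\gm(\sigma_i+\int f_i^p)$. This bound is at most $\gm\beta\rho_i^{d'}\le\gm\beta\rho_i^d$, so the radii are much smaller than $\rho_i$. All these balls, for $i\ge1$, form an admissible family $\cS'$ with $\|\cS'\|\le\gm\beta$.

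Let $x\in D_i\setminus S'$. A ball $B_\ell(y)$ of $\cS_1\setminus\cS_i$ has $2|x|\le|y|<1$. Its contribution to $\Theta_{\cS_1}(x)$ is therefore at most $\gm\ell^d\Om(|y|)$. Thus $\Theta_{\cS_1}(x)\le c_o+\gm\beta\le2c_o$. For $1\le j\le i$, either $w_j$ vanishes identically or \eqref{pot} applies with the index $j+1$. In both cases
\begin{equation}\label{pot2}
W_j\le\gm I_1f_j\quad\text{a.e. in }D_i\setminus S',\qquad1\le j\le i .
\end{equation}
Let $f_i^*$ be the Hardy--Littlewood maximal function of $f_i$. Since $x$ is not bad, splitting the Riesz potential at the radius $\ell$ gives
\[
I_1f_i(x)\le\gm\big(\ell f_i^*(x)+\ell^{1-M/p}\big)\quad\text{for all }\ell>0 .
\]
Optimizing in $\ell$, we get $W_i\le\gm(f_i^*)^{m/r}$, that is, $w_i^r\le\gm(f_i^*)^p$. By the maximal theorem,
\[
\int_{D_i\setminus S'}w_i^r\,dx\le\gm\int f_i^p\,dx .
\]
If $j\le i$, then at each point either $w_j\le2w_i$ or $w_j\le2\cdot2^{bi}$. Hence
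\[
w_j^r\le\gm w_i^r+\gm|x|^{-b(2-p)}W_j^p\quad\text{on }D_i .
\]
As $b<\vt$, the function $|x|^{-b(2-p)}$ belongs to $L^{N/p}(U_0)$. By \eqref{pot2} and the mapping property of $I_1$,
\[
\int_{U_{j+1}\setminus S'}w_j^r\,dx\le\gm\sum_{i\ge j}\int f_i^p\,dx\quad\text{for }j\ge1 .
\]
Multiply by $\Om_j$, sum over $j\ge1$, and use \eqref{good}. This proves \eqref{c2}.
\end{proof}

\section{The Proof of Theorem~\ref{T2}}\label{S:T2}
\subsection{Preliminaries}
Let $x_o=0$. By \eqref{thin} and \eqref{doub}, the numbers $h_j=[\dl_{d_*,\al}(\rho_j)]^s+2^{-j}$, $j\ge1$, are summable. Fix $\nu\in(0,1)$ with $\frac1s-\al\nu>p-1+\nu$. Taking $\beta=h_j^\nu$ in \eqref{delta}, we find for large $j$
\begin{equation}\label{split}
\cp_{p,d_*}\big(K_{\rho_j};h_j^\nu\rho_j^{d_*}\big)<h_j^{p-1+\nu}\rho_j^{N-p}.
\end{equation}
The parameters are chosen in the following order.
\begin{itemize}
\item First, $n_o\ge2$ with $n_o(\vt-p)\ge4$.
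\item Then $r\in(1,2)$ close to $1$, and $b\in[\frac{p+\vt}2,\vt)$ close to $\vt$, such that
\[
r\vt<N,\qquad n_o(r-1)\vt\le\tfrac\nu2,\qquad n_o(d'-d)\le\tfrac\nu8 .
\]
\item Then a large integer $n$, and after it a large $\Lm$. Both are fixed in \S\ref{SS:ind}.
\item Then a small $\beta\le\beta_o(\Lm)$, and $\kappa>0$ with $\kappa n\le1$, $2\kappa<rb-p$ and $n_o\kappa\le\frac\nu8$.
\item Last, a large integer $J$.
\end{itemize}

Let $K=K_{\rho_J}$. For $j\ge J$ take a family of balls as in \eqref{split}. Its balls of radius less than $h_j^{n_o}\rho_j$ have total capacity at most $\gm h_j^{n_o(\vt-p)}\rho_j^{N-p}$. Let $\mathcal F^j$ consist of the other balls that meet $\overline U_j\setminus U_{j+1}$. For large $J$ this family is admissible. Since $d_*-d=(r-1)\vt$,
\[
\sum_{\mathcal F^j}\ell^d\le h_j^{\nu-n_o(r-1)\vt}\rho_j^d\le h_j^{\nu/2}\rho_j^d .
\]
The part of $K\cap(\overline U_j\setminus U_{j+1})$ not covered by $\mathcal F^j$ is compact, with capacity at most $\gm h_j^{p-1+\nu}\rho_j^{N-p}$. By \eqref{psi} there is a Lipschitz function $\psi^j$ with values in $[0,1]$, equal to $1$ near this part and supported in $U_{j-1}\setminus U_{j+2}$, such that
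\[
\rho_j^p\int|D\psi^j|^p\,dx+|\{\psi^j>0\}|\le\gm h_j^{p-1+\nu}\rho_j^N .
\]

For $k\ge0$ define
\[
R_k=2^{-kn},\qquad\lm_k=\sum_{j\ge J}2^{-\kappa|j-kn|}h_j,\qquad\mu_k=2^b\sum_{i<k}\lm_i .
\]
Then $\frac12\le\lm_{k+1}/\lm_k\le2$ and $h_j\le2^{\kappa|j-kn|}\lm_k$. Moreover $\sum_k\lm_k\to0$ as $J\to\infty$.

Let $\mathcal F_k$ be the union of the families $\mathcal F^j$, $j\ge J$, with $\rho_j\ge\lm_k^{n_o}R_k$. Let $\psi_k$ be the maximum of all the $\psi^j$ and of a standard cutoff function that equals $1$ for $|x|\le2\lm_k^{n_o}R_k$ and vanishes for $|x|\ge3\lm_k^{n_o}R_k$. Then $\psi_k$ is Lipschitz, and $\zeta_{\mathcal F_k}(1-\psi_k)$ vanishes in a neighborhood of $K$.

In the variable $x/R_k$, and with $C$ independent of $k$ and $J$, we have
\begin{align*}
\int\Om(|x|)|D\psi_k|^p\,dx&\le C\lm_k^{p-1+\nu}\sum_{i\in\mathbb Z}2^{2\kappa|i|}\Om_i\rho_i^{N-p}+C\lm_k^{n_o(rb-p)}\le C\lm_k^{p-1+\nu},\\
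\|\mathcal F_k\|&\le C\lm_k^{\nu/2}\sum_{\rho_i\ge\lm_k^{n_o}}2^{\kappa|i|}\Om_i\rho_i^d\le C\lm_k^{\nu/2-n_o(d'-d+\kappa)}\le C\lm_k^{\nu/4}.
\end{align*}
Also, if $\rho_i\ge\lm_k/2$, the density of $\{\psi_k>0\}$ in $U_i$ is at most $C\lm_k+C\sup_{j\ge J}h_j^{p-1}$. Note that $p-1+\nu>m$, since $r-1<\nu$. We may therefore take $J$ so large that, for every $k$ and in the variable $x/R_k$,
\begin{equation}\label{ready}
\|\mathcal F_k\|\le\tfrac\beta2,\qquad\psi_k\text{ satisfies \eqref{h2} with }\lm=\lm_k .
\end{equation}
We require in addition that $\lm_k\le\frac1{12}$, $\mu_k+2\lm_k\le\frac12$, and $\Lm\sum_k\lm_k^{2-p}R_k^p<t_o$.

\subsection{The First Step}
Let $g(x,t)=g_1(x)g_2(t)$, where both factors are smooth with values in $[0,1]$. The function $g_1$ is supported in $U_J$ and equals $1$ near $0$. The function $g_2$ vanishes for $t\le0$ and equals $1$ for $t\ge\frac\Lm2\lm_0^{2-p}$.

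We shall build times $0=t_0<t_1<\dots$, and admissible families $\cS^k\supset\mathcal F_k$ that increase with $k$. On $(t_k,t_{k+1}]$ we set $a=\Lm^{-1}$ in $2S^k$, and $a=1$ elsewhere. The function $u$ is the unique solution of \eqref{eqa} with lateral values $g$ and $u(\cdot,0)=0$, extended by $g$ outside $E$. It satisfies $0\le u\le1$. Put
\[
w^k(x,t)=\frac{u(R_kx,\,t_k+\lm_k^{2-p}R_k^pt)-\mu_k}{\lm_k},\qquad\eta^k=\zeta_{\cS^k}(1-\psi_k).
\]
The inductive statement is that $w^k$, $\cS^k$ and $\eta^k$ satisfy \eqref{h1} in the variable $x/R_k$. For $k=0$ it holds with $\cS^0=\mathcal F_0$, because $w^0(\cdot,0)=0$.

\subsection{The Induction}\label{SS:ind}
Assume the statement for $k$. We work in the variable $x/R_k$ and write $w=w^k$. Continue $u$, with the coefficient determined by $\cS^k$, for the time $\Lm\lm_k^{2-p}R_k^p$. We have $w\le\lm_k^{-1}$. Since $\eta^k$ vanishes near $K$, the function $w_+\eta^k$ has zero lateral values. By \eqref{ready}, Lemma~\ref{L:ins} applies. Let $t_{k+1}$ correspond to the time $t$ that it provides, and set
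\[
\cS^{k+1}=\cS^k\cup\cS'\cup\mathcal F_{k+1}.
\]
We have $\Om(2^n\rho)\le2^{-nd'}\Om(\rho)$. Hence, in the variable $x/R_{k+1}$,
\begin{equation}\label{newS}
\|\cS^{k+1}\|\le\gm\,2^{-n(d'-d)}\beta+\tfrac\beta2 .
\end{equation}

Let $Y$ be the sum in \eqref{h1} at the stage $k+1$. With $\theta=\lm_{k+1}/\lm_k\ge\frac12$, a change of variables gives
\[
Y=2^{nN}\sum_j\Om_j\int_{U_{j+n}}\tilde w_j^{\,r}\,(\eta^{k+1})^M\,dx,\qquad\tilde w_j=\theta^{-1}\big(w(\cdot,t)-2^b-\theta2^{bj}\big)_+ .
\]
Since $b>1$, we have $\tilde w_j\le2w_i$ for every $i\le\max\{1,j-1\}$. Moreover $\eta^{k+1}=0$ on $S'$, and $\eta^{k+1}\le\eta^k$ outside $U_2$. We split $Y$ in three parts.
\begin{itemize}
\item For $j\ge2$, use $i=j-1$ and \eqref{c2}. These terms contribute at most $\gm2^{nN}\beta/\Lm$.
\item For $j\le1$ and $x\in U_2$, use $i=1$, \eqref{c2} and $\sum_{j\le1}\Om_j\le\gm$. The contribution is again at most $\gm2^{nN}\beta/\Lm$.
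\item For $j\le1$ and $x\in U_{j+n}\setminus U_2$, necessarily $i=j+n-1\le0$, and $\Om_j\le\gm2^{-n(N+1)}\Om_i$. By \eqref{c1}, the contribution is at most $\gm2^{-n}\beta$.
\end{itemize}
Altogether,
\begin{equation}\label{newY}
Y\le\gm\Big(2^{-n}+\frac{2^{nN}}\Lm\Big)\beta .
\end{equation}
The constants in \eqref{newS} and \eqref{newY} depend only on $N,p,r,b$. We fix $n$, and then $\Lm$, so that both right-hand sides are at most $\beta$. This closes the induction.

\subsection{The Proof Concluded}
The times $t_k$ increase to a limit $t_\infty<t_o$. Consider the term $j=0$ of \eqref{h1}, together with \eqref{h2} and \eqref{sig}. They show that $\{w^k(\cdot,0)>2\}\cap U_0$ has measure at most $\gm\beta$, which is less than $|U_0|$ for small $\beta$. Therefore
\[
u(\cdot,t_k)\le\mu_k+2\lm_k\le\tfrac12
\]
on a subset of $B_{R_k}$ of positive measure. For large $k$ this subset lies in $E$, because $g(\cdot,t_k)=1$ near $0$.

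Put $a=1$ for $t<0$ and for $t\ge t_\infty$. Extend $u$ by zero to negative times, and continue it as a solution past $t_\infty$. A translation in time that moves $t_\infty$ to $t_o$ completes the proof.\qed

\section{The Proofs of the Corollaries}\label{S:cor}
We use two observations. First, fix $d$ as in Theorem~\ref{T1}, and suppose that $\int_0^1\dl_{d,\al}^q\,d\rho/\rho=\infty$ for every $\al$. Then $x_o$ is universally $p$-regular: let $\rho\to0$ and then $R\to0$ in \eqref{main}. Second, suppose that $\int_0^1\dl^q\,d\rho/\rho<\infty$. Then $x_o$ is irregular for the elliptic $p$-laplacian \cite{KM}, and a stationary solution shows that it is not universally $p$-regular.

\begin{proof}[Proof of Corollary~\ref{C1}]
If $p>\frac{2N}{N+1}$, the two observations with $d=0$ give the equivalence.

Among the exponents $p\in(1,\frac{2N}{N+1}]$, let $\mathcal T$ be the set where \eqref{test} fails, and let $\mathcal I$ be the set where $x_o$ is not universally $p$-regular. Take $p\in\mathcal T\cup\mathcal I$ and $1<\tilde p<p$, and put $\tilde d=d_*(\tilde p)>d_*(p)$. For some $\al$ we have
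\[
\int_0^1\big[\dl^{(p)}_{d,\al}(\rho)\big]^{\frac1{p-1}}\frac{d\rho}\rho<\infty ,
\]
with $d=d_*(p)$ if $p\in\mathcal T$, and with $d=\tilde d$ if $p\in\mathcal I$. By \eqref{mono}, condition \eqref{thin} holds for $\tilde p$, with $s=\frac1{p-1}<\frac1{\tilde p-1}$. Hence $\tilde p\in\mathcal T$, and $\tilde p\in\mathcal I$ by Theorem~\ref{T2}.

Thus $p\in\mathcal T\cup\mathcal I$ implies $(1,p)\subset\mathcal T\cap\mathcal I$. The two sets therefore differ by at most one point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
Put $\varepsilon(\rho)=\phi(\rho)/\rho$, and let $\rho$ be small. The set $K_\rho$ is covered by $\gm/\varepsilon(\rho)$ balls of radius $\gm\phi(\rho)$. It contains the cylinder $\{|x'|\le\phi(\rho/4),\ \rho/4\le x_N\le\rho/2\}$.

If $p>2-\frac2N$, then $d_*<1$. A family of balls with $\sum\ell_i<\rho/16$ misses the cross-sections of the cylinder for a set of heights of measure at least $\rho/8$. Since $p<N-1$, each of these discs has $p$-capacity $c\,\phi(\rho/4)^{N-1-p}$ in $\mathbb R^{N-1}$. Integrating over the heights, and using the covering for the upper bound, we get
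\[
c(\al)\,\varepsilon(\rho/4)^{N-1-p}\le\dl_{1,\al}(\rho)\le\dl(\rho)\le\gm\,\varepsilon(\rho)^{N-1-p}.
\]
The two observations give the claim.

If $p<2-\frac2N$, then $d_*>1$, and the covering shows that $\dl_{d_*,\al}(\rho)\le\gm(\al)\,\varepsilon(\rho)^{\al(d_*-1)}$. If some power of $\varepsilon$ is integrable against $d\rho/\rho$, Theorem~\ref{T2} applies with a large $\al$.

On the other hand, the cylinder contains a ball of radius $c\,\phi(\rho/4)$. Removing half of its volume leaves a set of comparable capacity, by the Sobolev inequality. Hence $\dl_{N,\al}(\rho)\ge c(\al)\,\varepsilon(\rho/4)^{N\al+N-p}$. If no power of $\varepsilon$ is integrable, the first observation applies with $d=N$.
\end{proof}

\end{document}
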